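\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{valuesthm}{Theorem~\ref{thm:values}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\E{\mathbb E}
\def\spr{\textnormal{s}\pi}
\def\scl{\textnormal{scl}}
\def\st{\textnormal{st}}
\def\std{\textnormal{std}}

\begin{document}

\title{The values of stable primitivity rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove Wilton's conjecture that the stable primitivity rank $\spr(w)$ of a
word in a free group equals $\pi(w)-1$, where $\pi$ is primitivity rank, and we
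determine exactly which pairs $(\pi(w),\spr(w))$ occur. We also disprove the
Hanany--Puder conjecture on word measures, for both symmetric and unitary
groups, and show that primitivity rank is NP-hard to compute.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $F$ be a finitely generated free group. The \emph{primitivity rank}
$\pi(w)$ of $w\in F$, introduced by Puder~\cite{Puder}, is the least rank of a
subgroup of $F$ which contains $w$ as a non-primitive element. If there is no
such subgroup, then $\pi(w)=\infty$. This number controls the fixed points of
$w$-random permutations~\cite{PP} and the subgroups of the one-relator group
defined by $w$~\cite{LW_negative}.

Wilton~\cite{Wilton_curvature} defined a stable version $\spr(w)$, in which one
may use several copies of $w$ at once and divide the complexity by the number
of copies. We recall the definition in Section~\ref{sec:diagrams}. It is
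immediate that $\spr(w)\le\pi(w)-1$, and the following is known.

\begin{theorem}[Helfer--Wise, Louder--Wilton, Wilton]\label{thm:known}
Let $w\in F$ be nontrivial and not primitive. Then $\spr(w)$ is rational. It
equals $0$ if $\pi(w)=1$, it equals $1$ if $\pi(w)=2$, and it is greater than
$1$ if $\pi(w)\ge3$.
\end{theorem}

The case $\pi(w)=2$ is the $w$-cycles theorem of \cite{HW, LW_stackings}, the
case $\pi(w)\ge 3$ comes from \cite{LW_negative, LW_uniform}, and rationality is
proved in \cite{Wilton_curvature}. See also \cite{PS}. Wilton conjectured that
\begin{equation}\label{eq:wilton}
\spr(w)=\pi(w)-1
\end{equation}
for every $w$; see \cite{Wilton_curvature, PS}. Its probabilistic counterpart is
the conjecture of Hanany and Puder \cite{HP} that
\begin{equation}\label{eq:HP}
\E_w[\psi]=O\bigl((\dim\psi)^{1-\pi(w)}\bigr)\qquad\text{as }N\to\infty
\end{equation}
for every stable irreducible character $\psi$ of the symmetric groups $S_N$, and
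likewise for the unitary groups $U(N)$. Here $\E_w[\psi]$ is the average of
$\psi(w)$ when the generators of $F$ are replaced by independent uniformly
random group elements. For $S_N$, the bound \eqref{eq:HP} is known when $\psi$
is the standard character \cite{PP} and when $\pi(w)=2$ \cite{Cassidy}. For the
nontrivial stable irreducible characters other than the standard one, Hanany
and Puder proved the weaker bound $O(N^{-\pi(w)})$ for all non-powers $w$.

\subsection{Result}

Both conjectures are false. Our smallest counterexample is
\[
w=x\,t\,(x^2y^2)^2\,t^{-1}\in F(x,y,t).
\]
It has $\pi(w)=3$ and $\spr(w)=3/2$. For the character $\psi$ of $S_N$ with
partition $(N-2,2)$, the average $\E_w[\psi]$ has order $N^{-3}$, whereas
\eqref{eq:HP} predicts $O(N^{-4})$. In fact, the known relations between $\pi$
and $\spr$ are the only ones.

\begin{valuesthm}
As $w$ ranges over the nontrivial, non-primitive elements of finitely generated
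free groups, the pair $(\pi(w),\spr(w))$ takes exactly the values $(1,0)$,
$(2,1)$, and $(k,r)$ with $k\ge3$ an integer and $r\in\Q\cap(1,k-1]$.
\end{valuesthm}

In particular, every rational number $r\geq 1$ is a stable primitivity rank, and
\eqref{eq:wilton} does not hold even up to a multiplicative constant. We deduce
this from Theorem~\ref{thm:program}, which describes a family of words for which
$\spr$ is the value of an explicit linear program and $\pi-1$ is the value of
the corresponding integer program.

The method comes from the computation of stable commutator length by linear
programming, due to Calegari~\cite{Calegari_rational}, and extended by
Walker to free products of cyclic groups~\cite{Walker}. Walker cuts
a surface into small pieces of several kinds, records only how many there are of
each, and shows that any collection satisfying some linear constraints can be
glued back together. The pieces for a finite cyclic factor remember a position
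modulo its order and are strung into cycles, which resemble the circles in
Section~\ref{sec:stars}. We use linear programming in the opposite
direction: we start with the linear constraints we want, and we design a word
whose pieces obey them. The other ingredients are also borrowed. Joining several
words into one by conjugating them with new letters is a familiar device in the
theory of stable commutator length~\cite{Calegari_scl}, we recognize
irreducibility by Whitehead graphs as in~\cite{Wilton_essential}, and the
character computations use the classical formulas of Frobenius and Schur.

\subsection{Overview of the paper}

Section~\ref{sec:diagrams} defines $\spr$ and gives one tool for upper bounds and
one for lower bounds. Section~\ref{sec:examples} uses them to disprove
\eqref{eq:wilton}. Section~\ref{sec:stars} generalizes the examples and proves
Theorem~\ref{thm:program}. Section~\ref{sec:applications} proves
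Theorem~\ref{thm:values}, disproves \eqref{eq:HP}, and gives consequences for
one-relator groups and for computational complexity.

\section{Irreducible diagrams}
\label{sec:diagrams}

\subsection{Definition}

Fix a basis of $F$. A \emph{core graph} is a finite, possibly disconnected,
directed graph with edges labeled by basis elements, such that every vertex has
valence at least $2$ and has at most one incoming and one outgoing edge with
each label. If a reduced word $u$ can be read along a path starting at a vertex
$v$, then that path is unique, and we write $v\cdot u$ for its endpoint. The
partial map $v\mapsto v\cdot u$ is injective.

\begin{definition}
Let $w\ne1$ be cyclically reduced. A \emph{diagram} for $w$ is a core graph
$\Gamma$ with a nonempty set of vertices $V$ such that $w$ can be read from every
vertex of $V$, and $V\cdot w=V$. Its \emph{degree} is $d=|V|$. The $d$ paths
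which read $w$ from $V$ join up into closed paths, called the \emph{loops} of the
diagram. The diagram is \emph{irreducible} if for every component $\Gamma'$ of
$\Gamma$,
\begin{enumerate}
\item $\pi_1(\Gamma')$ has no nontrivial free product decomposition in which each
loop in $\Gamma'$ is conjugate into a factor, and
\item if $\Gamma'$ is a circle, then the loops go around it at least twice in
total.
\end{enumerate}
\end{definition}

In the terminology of \cite{PS}, these are the efficient algebraic diagrams which
are not an isomorphism on any component. Efficiency says that distinct lifts of a
position in $w$ lie at distinct places in $\Gamma$, which we have expressed by
making $V$ a set of vertices. The \emph{stable primitivity rank} is
\[
\spr(w)=\inf_{(\Gamma,V)}\frac{-\chi(\Gamma)}{|V|},
\]
where $(\Gamma,V)$ runs over the irreducible diagrams for $w$.

If we only allow degree $1$, the infimum is $\pi(w)-1$. Indeed, an irreducible
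diagram of degree $1$ is connected, and $w$ is not primitive in its fundamental
group. Conversely, if $H$ has least rank among the subgroups in which $w$ is not
primitive, then $w$ lies in no proper free factor of $H$, so the Stallings graph
of $H$ is an irreducible diagram of degree $1$.

\subsection{Two tests}

The \emph{Whitehead graph} of a diagram at a vertex $v$ has a vertex for each
half-edge of $\Gamma$ at $v$. It has an edge for each passage of a loop through
$v$, joining the two half-edges used. We write $x_{\rm in}$ and $x_{\rm out}$ for
the incoming and outgoing half-edges labeled $x$. Call a graph
\emph{$2$-connected} if it is connected, has no cut vertex, and has all valences
at least $2$. A graph with a cycle through all its vertices is $2$-connected;
here two parallel edges count as a cycle. The following is Whitehead's lemma for
graphs.

\begin{lemma}[see \cite{Wilton_essential}, Section~3]\label{lem:whitehead}
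A diagram whose Whitehead graphs are all $2$-connected is irreducible.
\end{lemma}

For lower bounds, we will replace $\Gamma$ by a $2$-complex and discard the cells
which can be collapsed.

\begin{lemma}\label{lem:collapse}
Let $(\Gamma,V)$ be an irreducible diagram, and let $Z$ be a finite combinatorial
$2$-complex which deformation retracts to $\Gamma$. Let $L$ be a collection of
closed edge paths in $Z$ obtained from the loops by homotopy. Then there is a set
$C$ of $2$-cells with the following properties, where $Y$ denotes the graph which
is the union of $L$ and the boundaries of the cells in $C$.
\begin{enumerate}
\item Every edge of $Y$ is crossed at least twice in total by $L$ and the
boundaries of the cells in $C$.
\item $-\chi(\Gamma)\ge-\chi(Y)-|C|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose an edge is crossed exactly once by the boundaries of the $2$-cells and is
not crossed by $L$. Remove that edge and the adjacent $2$-cell. This is a
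deformation retraction which fixes $L$. Repeat for as long as possible, call the
result $Z'$, and let $C$ be its set of $2$-cells.

If (1) fails, then some edge $e$ of $Z'$ lies on no $2$-cell and is crossed exactly
once by $L$, say by $\gamma\in L$. Let $Z''$ be the component containing $e$. The
edge $e$ does not separate $Z''$, we have
$\pi_1(Z'')=\pi_1(Z''\setminus e)*\langle\gamma\rangle$, and every other loop in
$Z''$ is conjugate into the first factor. If this factor is nontrivial, the first
condition for irreducibility fails. If it is trivial, then there are no other
loops in $Z''$, since all loops are essential, and the second condition fails.
This proves (1).

Every component of $Z'$ has nontrivial fundamental group, so no component of its
$1$-skeleton is a tree. Passing to a subgraph of such a graph cannot increase
$-\chi$. Hence $-\chi(Y)\le-\chi(Z')+|C|=-\chi(\Gamma)+|C|$.
\end{proof}

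We say that the cells in $C$ \emph{survive}.

\section{A family of counterexamples}
\label{sec:examples}

The words in this section already disprove \eqref{eq:wilton}, and the proof shows
the main steps of Section~\ref{sec:stars} with less notation.

\subsection{Notation}

For integers $p,q\ge1$, let $F$ have basis $x,t,y_1,\dots,y_p$, and set
\[
u=x^qy_1^2\cdots y_p^2,\qquad w_{p,q}=x\,t\,u^2\,t^{-1}.
\]
We call the first letter of $w_{p,q}$ its \emph{head}.

\begin{proposition}\label{prop:examples}
We have $\pi(w_{p,q})=p+2$ and $\spr(w_{p,q})=1+p/q$.
\end{proposition}

The idea is that a copy of $u^2$ can be placed in two ways. It can run twice
around a circle of its own, which adds nothing to $-\chi$. Alternatively, its
subword $x^q$ can run along heads, which adds $p$. Every head must be covered in
the second way, but one such piece covers $q$ heads.

\subsection{Building diagrams}

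\begin{lemma}\label{lem:examples_1}
The word $w_{p,q}$ has an irreducible diagram of degree $q$ with $-\chi=q+p$, and
one of degree $1$ with $-\chi=1+p$.
\end{lemma}
\begin{proof}
Start with a cycle of $q$ edges labeled $x$, with vertex set
$V=\{v_i \mid i\in\Z/q\Z\}$ and $v_i\cdot x=v_{i+1}$. Add edges from $v_0$ to itself
labeled $t,y_1,\dots,y_p$. For each $i\ne0$, add a new circle which reads $u$, and
a $t$-edge from $v_i$ to the vertex of this circle where $u$ begins. The result is
a core graph $\Gamma$ with $-\chi(\Gamma)=q+p$. The word $u$ reads a closed path at
each vertex $v_i\cdot t$, so $v_{i-1}\cdot w_{p,q}=v_i$, and $(\Gamma,V)$ is a diagram.

The Whitehead graph at $v_0$ contains the cycle with vertices
\begin{equation}\label{eq:cycle}
x_{\rm in},\ t_{\rm out},\ x_{\rm out},\ t_{\rm in},\
(y_p)_{\rm in},\ (y_p)_{\rm out},\ \dots,\ (y_1)_{\rm in},\ (y_1)_{\rm out}.
\end{equation}
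For $i\ne0$, the vertices $v_i$ and $v_i\cdot t$ have valence $3$, and their
Whitehead graphs contain a triangle. Every other vertex has valence $2$ and is
passed through twice. So the diagram is irreducible by Lemma~\ref{lem:whitehead}.

For degree $1$, take the rose with $p+2$ petals. Its Whitehead graph also contains
the cycle \eqref{eq:cycle}.
\end{proof}

\subsection{Decomposing diagrams}

\begin{lemma}\label{lem:examples_2}
Every irreducible diagram $(\Gamma,V)$ of degree $d$ for $w_{p,q}$ satisfies
$-\chi(\Gamma)\ge d+p\lceil d/q\rceil$.
\end{lemma}
\begin{proof}
For each vertex $v$ from which $u$ can be read, add a new edge from $v$ to
$v\cdot u$, called a \emph{shortcut}, and a $2$-cell between the shortcut and the
path reading $u$. The resulting complex $Z$ deformation retracts to $\Gamma$.
Homotope each of the $d$ copies of $w_{p,q}$ so that it crosses an $x$-edge, a
$t$-edge, two shortcuts, and then a $t$-edge backwards. Apply
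Lemma~\ref{lem:collapse}, and let $n$ be the number of surviving cells. We examine
each kind of edge in $Y$.

The heads cross $d$ distinct $x$-edges, each of which must also lie on a surviving
cell. Therefore $qn\ge d$.

No cell contains a $t$-edge. The loops cross $d$ distinct $t$-edges forwards and
$d$ distinct $t$-edges backwards, so these must be the same $d$ edges. Comparing
endpoints gives $V\cdot x=V$ and $(V\cdot t)\cdot u^2=V\cdot t$. Thus the shortcuts
crossed by the loops form cycles. A shortcut lies on only one cell, so the
shortcut of every surviving cell belongs to one of these cycles.

The surviving cells cross $n$ distinct edges as the first letter of $y_i^2$ and $n$
distinct edges as the second letter. Nothing else crosses a $y_i$-edge, so again
these are the same $n$ edges. Let $U$ be the set of $n$ vertices at which the
surviving cells finish reading $x^q$. By induction on $i$, we get $U\cdot y_i=U$ for
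all $i$. So each vertex of $U$ is the terminal vertex of both an $x$-edge and a
shortcut in $Y$.

It follows from these descriptions that every vertex of $Y$ is the terminal vertex
of an $x$-edge or a shortcut in $Y$. If there are $e$ edges of these two kinds, then
$Y$ has at most $e-n$ vertices and exactly $e+d+pn$ edges. Hence
$-\chi(\Gamma)\ge-\chi(Y)-n\ge d+pn$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:examples}]
By Lemmas~\ref{lem:examples_1} and~\ref{lem:examples_2}, the least value of
$-\chi(\Gamma)/d$ is $1+p/q$ over all irreducible diagrams, and it is $1+p$ over
those of degree $1$.
\end{proof}

\section{Words from linear programs}
\label{sec:stars}

\subsection{Introduction}

Lemma~\ref{lem:examples_2} comes down to minimizing $d+pn$ subject to the single
constraint $qn\ge d$. We now allow several heads and several words like $u$, and we
allow these words to be nested in one another. This produces enough linear
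programs to prove Theorem~\ref{thm:values}.

\subsection{Stars}

For $r\ge2$, write
\[
\st(g_1,\dots,g_r)=(s_1g_1s_1^{-1})(s_2g_2s_2^{-1})\cdots(s_rg_rs_r^{-1}),
\]
where $s_1,\dots,s_r$ are new basis elements. Each use of the symbol $\st$
introduces its own new basis elements. We call such a word a \emph{star}, its $r$
factors its \emph{legs}, and the $g_i$ their \emph{labels}. The new letter belonging
to a leg $\ell$ is denoted $s_\ell$.

\begin{definition}
Fix a finite set of \emph{basic letters}. A \emph{star system} is a sequence of
stars $u_0,\dots,u_m$ such that
\begin{enumerate}
\item each label of $u_i$ is either a positive power of a basic letter, or is
$u_j^2$ for some $j>i$, and
\item for each $j\ge1$, exactly one leg in the system has label $u_j^2$.
\end{enumerate}
The leg in (2) is the \emph{parent leg} of $u_j$, and we write $j^*$ for the index
of the star to which it belongs. The \emph{word of the system} is $w=u_0$, an
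element of the free group on the basic letters and the $s_\ell$.
\end{definition}

Every $u_i$ is cyclically reduced as written. Let $r_i$ be its number of legs. A
leg $\ell$ whose label is a power of the basic letter $x$ is an \emph{$x$-leg}, and
we denote the exponent by $a_\ell$.

\subsection{The feasible polyhedron}

For $z=(z_0,\dots,z_m)\in\R^{m+1}$ and a leg $\ell$ of $u_i$, write $z_\ell=z_i$. Let
$P$ be the polyhedron of nonnegative vectors with $z_0=1$ which satisfy
\begin{equation}\label{eq:parent}
z_j\le2z_{j^*}
\end{equation}
for every $j\ge1$, and
\begin{equation}\label{eq:cover}
z_\ell\le\sum_{x\text{-legs }\ell'\ne\ell}a_{\ell'}z_{\ell'}
\end{equation}
for every basic letter $x$ and every $x$-leg $\ell$ with $a_\ell=1$. Define
\[
f(z)=\sum_{i=0}^m(r_i-1)z_i.
\]

\begin{theorem}\label{thm:program}
Let $w$ be the word of a star system for which $P$ is nonempty. Then
\[
\spr(w)=\min_{z\in P}f(z)\qquad\text{and}\qquad
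\pi(w)-1=\min_{z\in P\cap\Z^{m+1}}f(z).
\]
\end{theorem}

We need to pass from diagrams to vectors and back. The first direction follows
the proof of Lemma~\ref{lem:examples_2}.

\begin{lemma}\label{lem:stars_1}
Given an irreducible diagram $(\Gamma,V)$ of degree $d$ for $w$, there is $z\in P$
such that $dz$ is integral and $f(z)\le-\chi(\Gamma)/d$.
\end{lemma}
\begin{proof}
For each $j\ge1$ and each vertex $v$ from which $u_j$ can be read, add an edge from
$v$ to $v\cdot u_j$, called a \emph{$j$-shortcut}. A path in $\Gamma$ which reads $u_i$
has a \emph{short form}, obtained by replacing each label $u_j^2$ of $u_i$ with two
$j$-shortcuts. Attach a $2$-cell between every $j$-shortcut and the short form of
the corresponding path reading $u_j$, and call it a \emph{$j$-cell}.

A $j$-shortcut appears once on its own cell, and otherwise only on $j^*$-cells.
We can therefore collapse the $j$-cells through their shortcuts in the order
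$j=1,\dots,m$, so the complex deformation retracts to $\Gamma$. Homotope the $d$
copies of $w=u_0$ to their short forms, and apply Lemma~\ref{lem:collapse}. Put
$V_0=V$, and for $j\ge1$ let $V_j$ be the set of initial vertices of the shortcuts
of the surviving $j$-cells. Set $n_i=|V_i|$ and $z_i=n_i/d$. The graph $Y$ consists
of the short forms of $u_i$ starting at $V_i$, for $i\ge0$, together with the
$j$-shortcuts starting at $V_j$, for $j\ge1$. Together these paths cross each edge
of $Y$ at least twice.

Let $\ell$ be a leg of $u_i$ with label $g$. Only the $n_i$ short forms of $u_i$ use
the letter $s_\ell$. They cross $n_i$ distinct $s_\ell$-edges forwards and $n_i$
distinct $s_\ell$-edges backwards, so these are the same edges. Comparing initial
vertices, the short forms occupy the same set of vertices before and after the leg
$\ell$. By induction along the legs, this set is $V_i$. Comparing terminal vertices,
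the set $V_\ell=V_i\cdot s_\ell$ satisfies
\begin{equation}\label{eq:invariant}
V_\ell\cdot g=V_\ell.
\end{equation}

Each of the $n_j$ shortcuts belonging to surviving $j$-cells must also be crossed by
a short form of $u_{j^*}$. This gives \eqref{eq:parent}. If $\ell$ is an $x$-leg of
$u_i$ with $a_\ell=1$, then its label crosses $n_i$ distinct $x$-edges, each of which
must also be crossed by the label of another $x$-leg. This gives \eqref{eq:cover}.
So $z\in P$.

Let $Y'$ be the union of the shortcuts and the edges with basic labels in $Y$. By
\eqref{eq:invariant} and the previous paragraph, $Y'$ is a union of directed cycles,
so $\chi(Y')\le0$. It contains every $V_\ell$, and every $V_j$ with $j\ge1$. Thus $Y$
is obtained from $Y'$ by adding at most $n_0$ vertices and exactly $\sum_ir_in_i$
edges. We conclude that
\[
-\chi(\Gamma)\ge-\chi(Y)-\sum_{j\ge1}n_j\ge\sum_{i\ge0}(r_i-1)n_i=d\,f(z).\qedhere
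\]
\end{proof}

\begin{lemma}\label{lem:stars_2}
Given a rational vector $z\in P$, there is an irreducible diagram $(\Gamma,V)$ for
$w$ with $-\chi(\Gamma)/|V|=f(z)$. If every entry of $z$ is $0$ or $1$, then we can
take $|V|=1$.
\end{lemma}
\begin{proof}
We assemble $\Gamma$ from two kinds of pieces: disjoint \emph{circles}, and
\emph{centers}, which are vertices with an outgoing $s_\ell$-edge for each leg $\ell$
of one star. For a suitable integer $d$, each leg $\ell$ will receive a set $V_\ell$
of $dz_\ell$ vertices which is permuted by the label of $\ell$. The paths which read
this label from $V_\ell$ are the \emph{$\ell$-paths}. We will ensure that every edge of
every circle is crossed at least twice by the $\ell$-paths which run around that
circle.

\emph{Circles for the basic letters.} Let $A$ be a common multiple of all the
exponents $a_\ell$. Choose $d$ so that $dz$ is integral and all the numbers
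$b_\ell=da_\ell z_\ell/A$ are even integers. Fix a basic letter $x$, and take $b_\ell$
tokens for each $x$-leg $\ell$. We claim that the tokens can be paired so that two
tokens of the same leg $\ell$ are paired only if $a_\ell\ge2$. If some $b_\ell$ exceeds
the sum of the others, then $a_\ell\ge2$ by \eqref{eq:cover}. Pair all other tokens
with tokens of $\ell$, and pair the even number which remain among themselves.
Otherwise, list the tokens leg by leg. If there are $2M$ of them, then no leg has
more than $M$, and we pair the $k$th token with the $(k+M)$th.

For each pair, make a circle of $A$ edges labeled $x$, with vertex set $\Z/A\Z$. For
each of the two tokens, if it belongs to $\ell$, put one residue class modulo $a_\ell$
on this circle into $V_\ell$. Use different classes if the tokens belong to the same
leg. Then $|V_\ell|=b_\ell A/a_\ell=dz_\ell$, the set $V_\ell$ is permuted by $x^{a_\ell}$,
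and each edge of the circle is crossed twice.

If $z$ has entries $0$ and $1$, we instead take $d=1$. For each $x$ which has an $x$-leg
with $z_\ell=1$, make one circle consisting of a single $x$-edge, and let $V_\ell$ be its
vertex for all such legs. The edge is crossed at least twice by \eqref{eq:cover}.

\emph{Centers.} We treat the stars in the order $i=m,\dots,0$. When we reach $u_i$,
the sets $V_\ell$ have been defined for all its legs. Add a set $V_i$ of $dz_i$ new
vertices. For each leg $\ell$ of $u_i$, join $V_i$ to $V_\ell$ by $s_\ell$-edges according
to an arbitrary bijection. Every leg of $u_i$ now permutes $V_i$, so $u_i$ does too.
If $i\ge1$, we must still define $V_\ell$ for the parent leg $\ell$ of $u_i$. We will do
it so that
\begin{equation}\label{eq:used}
V_i\subseteq V_\ell\cup V_\ell\cdot u_i.
\end{equation}

If $z_i\le z_{i^*}$, add $d(z_{i^*}-z_i)$ new circles which read $u_i$. Let $V_\ell$
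consist of $V_i$ and the vertices where $u_i$ begins on the new circles. The $\ell$-paths
read $u_i^2$, so they go twice around each new circle. This case always applies when
$z$ has entries $0$ and $1$.

Otherwise $1/2\le z_{i^*}/z_i<1$, by \eqref{eq:parent}. Free groups are residually
finite $2$-groups, so there is a finite quotient $Q$ of $F$ in which $u_i$ has even
order. Replace the graph built so far by its cover with fiber $Q$, in which
$(v,h)\cdot s=(v\cdot s,hs)$ for each basis element $s$. Replace all the chosen vertex
sets and circles by their preimages, and multiply $d$ by $|Q|$. Everything arranged so
far is preserved, and now all cycles of $u_i$ on $V_i$ have even length. Write
$z_{i^*}/z_i=1-K'/(2K)$ with integers $0<K'\le K$. Take $K$ disjoint copies of the graph,
and multiply $d$ by $K$. In $K'$ of the copies, put every second vertex of each
$u_i$-cycle in $V_i$ into $V_\ell$. In the other copies, put all of $V_i$ into $V_\ell$.
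Then $V_\ell$ has size $dz_{i^*}$, is permuted by $u_i^2$, and satisfies \eqref{eq:used}.

\emph{The diagram.} Let $\Gamma$ be the final graph, and let $V=V_0$. Different legs
use different letters, and no edge is attached to a circle which already uses its
label, so $\Gamma$ is a core graph. Thus $(\Gamma,V)$ is a diagram of degree $d$. Circles
contribute nothing to $-\chi$, and a center in $V_i$ contributes $r_i-1$, so
$-\chi(\Gamma)=d\,f(z)$. By \eqref{eq:used} and induction on $i$, the loops read $u_i$ from
every vertex of $V_i$, and hence they contain all the $\ell$-paths.

We check the Whitehead graphs. At a center $v\in V_i$, let $s_1,\dots,s_{r_i}$ be the
outgoing half-edges, in the order of the legs. Each $s_k$ with $k<r_i$ is joined to
$s_{k+1}$. If an edge of the parent leg ends at $v$, its half-edge is joined to $s_1$ and
to $s_{r_i}$. If not, then either $i=0$ or $v$ is the midpoint of an $\ell$-path reading
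$u_i^2$. In both cases one copy of $u_i$ is followed by another at $v$, so $s_{r_i}$ is
joined to $s_1$. Hence there is always a cycle through all the half-edges at $v$.

Now let $v$ lie on a circle, and let $e$ and $e'$ be the half-edges of the circle before
and after $v$. At least two crossings by $\ell$-paths arrive at $v$ along $e$. One which
continues past $v$ gives an edge from $e$ to $e'$. If an $\ell$-path ends at $v$, then
$v\in V_\ell$, an $\ell$-path also begins at $v$, and we get the path
$e,(s_\ell)_{\rm in},e'$. At most one $\ell$-path ends at $v$ for each $\ell$, and these
account for all the other half-edges at $v$. So the Whitehead graph is a union of at
least two internally disjoint paths from $e$ to $e'$, and it is $2$-connected. By
Lemma~\ref{lem:whitehead}, the diagram is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:program}]
The polyhedron $P$ is rational and $f$ has positive integer coefficients, so $f$
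attains its minimum on $P$ at a rational vector. Lemmas~\ref{lem:stars_1}
and~\ref{lem:stars_2} give the formula for $\spr(w)$.

If we replace every positive entry of a vector in $P$ by $1$, then \eqref{eq:parent} and
\eqref{eq:cover} still hold. So $P\cap\Z^{m+1}$ is nonempty, and $f$ attains its minimum
there at a vector with entries $0$ and $1$. The two lemmas in degree $1$ give the
formula for $\pi(w)$.
\end{proof}

\section{Applications}
\label{sec:applications}

\subsection{The possible values}

\begin{theorem}\label{thm:values}
As $w$ ranges over the nontrivial, non-primitive elements of finitely generated
free groups, the pair $(\pi(w),\spr(w))$ takes exactly the values $(1,0)$,
$(2,1)$, and $(k,r)$ with $k\ge3$ an integer and $r\in\Q\cap(1,k-1]$.
\end{theorem}
\begin{proof}
Theorem~\ref{thm:known} and the inequality $\spr\le\pi-1$ exclude all other values,
and the words $x^2$ and $[x,y]$ give the first two pairs.

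Given $(k,r)$, set $c=k-2$ and $\rho=r-1$, so that $0<\rho\le c$. Choose an integer
$a\ge2$ large enough that
\[
B=\frac{\rho(1+2a)-c}{2}>2,
\]
and write $B=2+p/q$ with integers $p\ge1$ and $q\ge2$. With basic letters $x,x',y$, let
$w$ be the word of the star system
\begin{align*}
u_0&=\st(x,\,u_1^2), & u_1&=\st(x,\,u_2^2,\,\underbrace{y^2,\dots,y^2}_{c-1}),\\
u_2&=\st(x^a,\,x',\,u_3^2), & u_3&=\st((x')^q,\,\underbrace{y^2,\dots,y^2}_{p}).
\end{align*}
Then $f(z)=1+cz_1+2z_2+pz_3$. The constraints \eqref{eq:parent} are $z_1\le2$,
$z_2\le2z_1$ and $z_3\le2z_2$, and the constraints \eqref{eq:cover} are
\[
1\le z_1+az_2,\qquad z_1\le1+az_2,\qquad z_2\le qz_3.
\]

Every $z\in P$ has $z_1>0$, since $z_1=0$ would force $z_2=0$. As $(1,1,0,0)\in P$, the
minimum of $f$ over integer vectors is $1+c$, and so $\pi(w)=k$.

The inequality $cz_1+Bz_2\ge\rho(z_1+az_2)$ holds at $(z_1,z_2)=(1,0)$, and it is an
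equality at $(1,2)$. It therefore holds whenever $0\le z_2\le2z_1$. For $z\in P$ we get
\[
f(z)\ge1+cz_1+Bz_2\ge1+\rho.
\]
Equality holds for the vector in $P$ with $z_1=1/(1+2a)$, $z_2=2z_1$ and $z_3=z_2/q$.
Hence $\spr(w)=r$.
\end{proof}

\subsection{Word measures}

Given a partition $\lambda$, the corresponding \emph{stable irreducible character} of
$S_N$ is the one with partition $(N-|\lambda|,\lambda)$, for $N$ large. Its dimension is a
polynomial in $N$ of degree $|\lambda|$. For $\lambda=(1)$ we get the standard character
$\std$, which is the number of fixed points minus one. We use two classical facts; see
\cite{HP}. For large $N$, a fixed polynomial in the numbers of cycles of each length is a
fixed finite linear combination of stable irreducible characters. Conversely, each
stable irreducible character is such a polynomial. In particular, the average of such a
polynomial over $S_N$ is eventually independent of $N$.

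If $\psi$ is an irreducible character of a compact group, Schur's lemma gives
\begin{equation}\label{eq:conj}
\E_t\bigl[\psi(gtht^{-1})\bigr]=\frac{\psi(g)\psi(h)}{\dim\psi}.
\end{equation}
All irreducible representations of $S_N$ are real, so for $S_N$ the formula of Frobenius
and Schur gives
\begin{equation}\label{eq:square}
\E_y\bigl[\psi(gy^2)\bigr]=\frac{\psi(g)}{\dim\psi}.
\end{equation}

\begin{proposition}\label{prop:symmetric}
Let $w=w_{p,q}$, and let $\psi$ be the irreducible character of $S_N$ with partition
$(N-q,q)$. Then
\[
\E_w[\psi]=\frac{1+O(1/N)}{N^p\dim\psi}.
\]
This has order $(\dim\psi)^{-1-p/q}$, while $1-\pi(w)=-1-p$. So \eqref{eq:HP} fails
whenever $q\ge2$.
\end{proposition}
\begin{proof}
Write $\psi(g^2)=\sum_\xi m_\xi\,\xi(g)$, where the sum is over a fixed finite set of
stable irreducible characters and the $m_\xi$ do not depend on $N$. Averaging over $t$ by
\eqref{eq:conj}, and then over the $y_i$ by \eqref{eq:square}, we find
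\[
\E_w[\psi]=\frac{\E\bigl[\psi(x)\psi(u^2)\bigr]}{\dim\psi}
=\frac1{\dim\psi}\sum_\xi\frac{m_\xi\,\E_x\bigl[\psi(x)\xi(x^q)\bigr]}{(\dim\xi)^p}.
\]
The numerators are eventually constant. The trivial character contributes $0$ to the sum,
and the characters with $|\lambda|\ge2$ contribute $O(N^{-2p})$. Since $\dim\std=N-1$, it
suffices to show that both factors in the numerator for $\xi=\std$ equal $1$.

The coefficient $m_{\std}$ is the average of $\psi(g^2)$ over $S_{N-1}$ minus its average
over $S_N$. By \eqref{eq:square}, each irreducible constituent contributes $1$ to such an
average. For $N>2q$, the restriction of $\psi$ to $S_{N-1}$ has two constituents, so
$m_{\std}=2-1=1$.

Let $I_j(x)$ be the number of $x$-invariant subsets of size $j$, so that $\psi=I_q-I_{q-1}$.
The average of $I_j$ over any symmetric group on at least $j$ points is $1$. So if we
condition on a given point lying in a cycle of $x$ of length $e\le q$, then for $j\le q$ the
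average of $I_j$ is $1$ when $j<e$ and $2$ when $j\ge e$. The conditional average of $\psi$
is therefore $0$ for $e<q$ and $1$ for $e=q$. Each length $e$ has probability $1/N$, and the
point is fixed by $x^q$ exactly when $e$ divides $q$. Summing over the $N$ points and using
$\E_x[\psi(x)]=0$, we get $\E_x[\psi(x)\,\std(x^q)]=1$.
\end{proof}

\begin{remark}
For $q=2$, the average has order $N^{-\pi(w)}$. So the bound which Hanany and Puder proved
is sharp for every value $\pi(w)\ge3$.
\end{remark}

For $U(N)$, a stable irreducible character is obtained by fixing the nonzero entries of
the highest weight and letting the number of zeros grow.

\begin{proposition}\label{prop:unitary}
For $q\ge2$, let $u=\st(x,\dots,x)$ have $q$ legs, and let
$w=x\,(t_1ut_1^{-1})(t_2u^{-1}t_2^{-1})$. Let $\psi$ be the character of $U(N)$ with highest
weight $(q,0,\dots,0,-q)$. Then $\pi(w)=q+2$, and there is $c>0$ such that
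$\E_w[\psi]\ge c\,(\dim\psi)^{-3+1/q}$ for all large $N$. So \eqref{eq:HP} fails for $U(N)$.
\end{proposition}
\begin{proof}
For any irreducible character $\eta$ of a compact group, \eqref{eq:conj} gives
\[
\E_w[\eta]=\frac{\E\bigl[\eta(x)\,|\eta(u)|^2\bigr]}{(\dim\eta)^2}
=\frac1{(\dim\eta)^2}\sum_\xi
\frac{\langle\eta\bar\eta,\xi\rangle\,\langle\eta\,\xi^q,1\rangle}{(\dim\xi)^{q-1}},
\]
where $\xi$ runs over the irreducible characters. Both inner products are multiplicities,
so every term is nonnegative.

First take $\eta=\std$ for $S_N$. The trivial character contributes $0$, and the term
$\xi=\std$ is nonzero and dominates the rest, so $\E_w[\std]$ has order $N^{-1-q}$. Puder and
Parzanchevski \cite{PP} proved that $\E_w[\std]$ has order exactly $N^{1-\pi(w)}$ for
non-primitive $w$, and it vanishes for primitive $w$. Hence $\pi(w)=q+2$.

Now take $\eta=\psi$, and keep only the term where $\xi$ has highest weight $(1,0,\dots,0,-1)$.
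This is the character of $\mathfrak{sl}_N$, of dimension $N^2-1$. It occurs in
$\psi\bar\psi$ because $\mathfrak{sl}_N$ acts nontrivially in the representation with
character $\psi$. Also $\bar\psi=\psi$ occurs in $\xi^q$, as the constituent of highest
weight. So $\E_w[\psi]\ge(\dim\psi)^{-2}N^{2-2q}$. Finally,
$\dim\psi=\binom{N+q-1}{q}^2-\binom{N+q-2}{q-1}^2$ has order $N^{2q}$.
\end{proof}

\subsection{Negative immersions}

Let $X_w$ be the presentation complex of the one-relator group defined by $w$. Louder and
Wilton \cite{LW_uniform} proved that if $\pi(w)\ge3$, then there is $\epsilon>0$ such that
$\chi(X')\le-\epsilon n$ for every finite irreducible complex $X'$ with $n$ two-cells which
immerses in $X_w$. A complex whose vertex links are all $2$-connected is irreducible.
Equation \eqref{eq:wilton} would allow $\epsilon=\pi(w)-2$.

\begin{corollary}
For no $k\ge3$ is there an $\epsilon>0$ which works for all words of primitivity rank $k$ in
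the free group of rank $k$.
\end{corollary}
\begin{proof}
Let $w=w_{p,q}$ with $p=k-2$ and $q$ odd. We modify the diagram of
Lemma~\ref{lem:examples_1} so that every copy of $w$ is a closed path. Take $q$ cycles of
$x$-edges, each of length $q$. Let $V$ be their vertex set, and let $U$ contain one vertex
from each. Add $y_1$-edges which permute $U$ cyclically, and for $i\ge2$ add a $y_i$-edge from
each vertex of $U$ to itself. Add $q-1$ new circles which read $u^q$. Let $V'$ consist of $U$
and the vertices where a copy of $u$ begins on a new circle.

Since $q$ is odd, $u^2$ permutes $V'$ in $q$ cycles of length $q$. We can therefore join $V$ to
$V'$ by $t$-edges so that $tu^2t^{-1}$ acts on $V$ as $x^{-1}$. Then $w$ fixes each vertex of $V$.
The Whitehead graphs are $2$-connected exactly as in Lemma~\ref{lem:examples_1}, with the
vertices of $U$ in the role of $v_0$, and the graph has $-\chi=q^2+pq$. Attaching a disk along
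each of the $q^2$ loops gives an irreducible complex $X'$ which immerses in $X_w$ and has
$\chi(X')=-pq$. Thus $\epsilon\le p/q$, and $q$ is arbitrarily large.
\end{proof}

\subsection{Complexity}

In the following, the rank of the free group is part of the input.

\begin{corollary}
Given $w$ and $k$, it is NP-complete to decide whether $\pi(w)\le k$. It is NP-hard to
approximate $\pi(w)$ within any constant factor.
\end{corollary}
\begin{proof}
An irreducible diagram of degree $1$ has at most $|w|$ edges, and primitivity can be tested in
polynomial time \cite{RVW}, so the problem is in NP.

Let $T_1,\dots,T_m$ be subsets which cover $\{x_1,\dots,x_n\}$, and let $\tau$ be the least
number of them which suffice to cover it. Approximating $\tau$ within any constant factor is
NP-hard \cite{DS}. Put $c=m+n$ and $u_0=\st(x_1,\dots,x_n,u_1^2,\dots,u_m^2)$. Let $u_j$ be a
star with $c+1$ legs, one labeled by each element of $T_j$ and the rest labeled $y^2$. The word
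$w=u_0$ has length polynomial in $c$, and $f(z)=c-1+c\sum_{j\ge1}z_j$.

The constraints \eqref{eq:cover} for the legs of $u_0$ say that $\sum_{T_j\ni x_i}z_j\ge1$ for
every $i$. All other constraints are automatic for vectors with entries $0$ and $1$. By
Theorem~\ref{thm:program}, $\pi(w)=c(\tau+1)$, which proves both hardness statements.
\end{proof}

\subsection{Extensions}

The words in the proof of Theorem~\ref{thm:values} lie in free groups of rank larger than
$k$. In the free group of rank $k$, Proposition~\ref{prop:examples} gives the values
$1+(k-2)/q$. We do not know whether every rational number in $(1,k-1]$ occurs there.

Stable commutator length satisfies $\spr(w)\le2\,\scl(w)$ \cite[Corollary~4.10]{PS}, so
\eqref{eq:wilton} would have implied Heuer's conjecture \cite{Heuer} that
$\pi(w)-1\le2\,\scl(w)$. Our examples do not decide that conjecture. They depend on the fact
that $u^2$ can close up by itself at no cost, but can also be used to cover a head. For
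oriented surfaces one would replace $u^2$ by the chain $u+u^{-1}$, and adding this chain never
changes $\scl$.

\begin{thebibliography}{99}

\bibitem{Calegari_scl}
D.~Calegari, \emph{scl}, MSJ Memoirs 20, Mathematical Society of Japan, 2009.

\bibitem{Calegari_rational}
D.~Calegari, Stable commutator length is rational in free groups,
\emph{J. Amer. Math. Soc.} 22 (2009).

\bibitem{Cassidy}
E.~Cassidy, Random permutations acting on $k$-tuples have near-optimal spectral gap and
$k=\mathrm{poly}(n)$, preprint, 2024.

\bibitem{DS}
I.~Dinur and D.~Steurer, Analytical approach to parallel repetition,
\emph{Proc. 46th ACM Symposium on Theory of Computing}, 2014.

\bibitem{HP}
L.~Hanany and D.~Puder, Word measures on symmetric groups,
\emph{Int. Math. Res. Not.} (2023), arXiv:2009.00897.

\bibitem{HW}
J.~Helfer and D.~T. Wise, Counting cycles in labeled graphs: the nonpositive immersions
property for one-relator groups, \emph{Int. Math. Res. Not.} (2016).

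\bibitem{Heuer}
N.~Heuer, \emph{Constructions in stable commutator length and bounded cohomology},
D.Phil. thesis, University of Oxford, 2019.

\bibitem{LW_stackings}
L.~Louder and H.~Wilton, Stackings and the $W$-cycles conjecture,
\emph{Canad. Math. Bull.} 60 (2017).

\bibitem{LW_negative}
L.~Louder and H.~Wilton, Negative immersions for one-relator groups,
\emph{Duke Math. J.} 171 (2022).

\bibitem{LW_uniform}
L.~Louder and H.~Wilton, Uniform negative immersions and the coherence of one-relator groups,
\emph{Invent. Math.} 236 (2024).

\bibitem{Puder}
D.~Puder, Primitive words, free factors and measure preservation,
\emph{Israel J. Math.} 201 (2014).

\bibitem{PP}
D.~Puder and O.~Parzanchevski, Measure preserving words are primitive,
\emph{J. Amer. Math. Soc.} 28 (2015).

\bibitem{PS}
D.~Puder and Y.~Shomroni, Stable invariants and their role in word measures on groups,
arXiv:2311.17733.

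\bibitem{RVW}
A.~Roig, E.~Ventura and P.~Weil, On the complexity of the Whitehead minimization problem,
\emph{Internat. J. Algebra Comput.} 17 (2007).

\bibitem{Walker}
A.~Walker, Stable commutator length in free products of cyclic groups, arXiv:1304.6312.

\bibitem{Wilton_essential}
H.~Wilton, Essential surfaces in graph pairs, \emph{J. Amer. Math. Soc.} 31 (2018),
arXiv:1701.02505.

\bibitem{Wilton_curvature}
H.~Wilton, Rational curvature invariants of $2$-complexes,
\emph{Proc. R. Soc. A} 480 (2024).

\end{thebibliography}

\end{document}
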